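\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=black,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Cuntz}[1]{\mathcal{O}_{#1}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\LR}{\mathbin{\#}}
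\newcommand{\lip}[2]{{}_{\hA}\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\TY}{TY}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Quantum symmetries outside the bootstrap class]{Finite quantum symmetries of nuclear $C^*$-algebras \\ outside the bootstrap class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equivariant UCT problem has a negative answer for finite quantum symmetries. A unitary fusion category with six simple objects has an action on the irrational rotation algebra $A_{\sqrt5}$ which cannot be built, in equivariant $KK$-theory, from actions on type I algebras. There is a nuclear example for a finite quantum group as well. The same fusion category has an action on the Cuntz algebra $\Cuntz{2}$ which is not $KK$-contractible, although all of its crossed products have zero $K$-theory. Equivariant bundles modelled on this action detect the group $gl_1(KU)^1(X)$ of twists of $K$-theory up to torsion.
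\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A separable $C^*$-algebra satisfies the universal coefficient theorem (UCT) of Rosenberg and Schochet \cite{RS} precisely if it lies in the bootstrap class, the part of Kasparov's category generated by the type I algebras. On this class $KK$-theory is the homotopy theory of $KU$-modules. Whether every separable nuclear $C^*$-algebra belongs to it is the UCT problem.

The theorem of Dadarlat and Pennig \cite{DP} shows how far the translation into topology can go. Bundles with fiber $D\otimes\K$, for a purely infinite strongly self-absorbing algebra $D$, are classified by the unit spectrum of the $K$-theory spectrum of $D$. Under the UCT this ring spectrum is a localization of $KU$ \cite{TW}. For $D=\Cuntz{\infty}$ one obtains the group $gl_1(KU)^1(X)$ of twists of $K$-theory, and for $D=\Cuntz{2}$ every bundle is trivial. Much recent work aims at the same picture in the presence of symmetries. For compact groups there are equivariant Dadarlat--Pennig theories \cite{EP,Kam}, an equivariant bootstrap class \cite{DEM}, and, for suitable groups, universal coefficient theorems on that class \cite{MN}.

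The symmetries that come from inclusions of finite index and finite depth are described by unitary fusion categories, among them the representation categories of finite quantum groups. Their equivariant $KK$-theory was constructed by Arano, Kitamura and Kubota \cite{AKK}. Inductive limits of finite-dimensional actions are classified by $K$-theory \cite{CHJ}, and Kitamura \cite{Kit} showed that every separable nuclear action is equivalent to one on a Kirchberg algebra. Evans and Jones \cite{EJ} constructed actions on noncommutative tori as limits of actions on circle algebras, and raised the possibility that limits of such elementary building blocks account for all classifiable actions. The question behind these developments is the equivariant UCT problem: \emph{does every action on a separable nuclear $C^*$-algebra lie in the class generated by the type I actions?} For quantum groups this is closely tied to the strong Baum--Connes property proposed by Meyer \cite{Mey} and formulated by Arano and Skalski \cite{AS}. To our knowledge no nuclear counterexample was known for any finite symmetry.

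In this article we answer the question in the negative. We use a generous version $\cB^{\cC}$ of the bootstrap class, generated by all tensor products of a type I action with an \emph{arbitrary} separable algebra carrying the trivial action (Definition~\ref{def:bootstrap}). What we exhibit is therefore an effect of the symmetry alone.

Our approach uses the Longo--Rehren product $P\LR B$ of two actions of a fusion category $\cC$ \cite{LR}. For a finite group this is the crossed product of the diagonal action on $P\otimes\overline{B}$, and for finite-dimensional $B$ the algebras $P\LR B$ play the role of the twisted crossed products of $P$ by subgroups. A Tambara--Yamagami category is $\Z/2$-graded, so in this case $P\LR B$ has a grading automorphism $\varepsilon$. We prove two statements about it.
\begin{itemize}
\item If the category is anisotropic and $P\in\cB^{\cC}$, then $\varepsilon$ acts trivially on $K_*(P\LR B)\otimes\Q$ for all $B$ (Theorem~\ref{thm:vanishing}).
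\item An even lattice of signature $(n,n)$, placed irrationally in $\R^{2n}$, gives an action of a Tambara--Yamagami category on a noncommutative torus $A$, and $\varepsilon$ acts nontrivially on $K_n(A\LR A)\otimes\Q$ (Theorem~\ref{thm:nonvanishing}).
\end{itemize}
Both apply to rings of integers of real quadratic fields of odd discriminant. This leads to the following result.

\begin{theorem}\label{thm:main}
Let $d>1$ be squarefree with $d\equiv1 \bmod 4$, for instance $d=5$. Let $\cC_d$ be the Tambara--Yamagami category of $\Z/d$ with bicharacter $e^{4\pi i ab/d}$ and positive sign.
\begin{enumerate}[{\rm (a)}]
\item There is an action of $\cC_d$ on the irrational rotation algebra $A=A_{\sqrt d}$ which does not belong to $\cB^{\cC_d}$. It is not $KK^{\cC_d}$-equivalent to any inductive limit of actions on type I algebras.
\item There is an action of $\cC_d$ on an algebra $N\cong\Cuntz{2}$ such that $K_*(N\LR P)=0$ for every action on a type I algebra $P$, whereas $K_*(N\LR A)\otimes\Q\neq0$. In particular $N$ is not $KK^{\cC_d}$-contractible.
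\item Let $\cA$ and $\cA'$ be locally trivial bundles with fiber $\Cuntz{\infty}\otimes\K$ over a finite CW-complex $X$. If $\cA\otimes N$ and $\cA'\otimes N$ are equivariantly isomorphic over $X$, then $[\cA]-[\cA']$ is a torsion element of $gl_1(KU)^1(X)$.
\item There are a finite quantum group $\GG$, with $\dim C(\GG)=1764$, and a separable nuclear $\GG$-$C^*$-algebra which does not belong to $\cB^{\GG}$.
\end{enumerate}
\end{theorem}

By (b), no universal coefficient theorem or K\"unneth theorem whose input is the $K$-theory of crossed products can hold for all nuclear actions, even on a strongly self-absorbing algebra. By (c), the same input does not determine the equivariant Dixmier--Douady theory: the bundles $\cA\otimes N$ have fiber $\Cuntz{2}\otimes\K$, and they and all their crossed products are trivial as ordinary bundles. Part (d) disproves the strong Baum--Connes property of \cite{AS} for a finite quantum group with nuclear coefficients. We do not settle the ordinary UCT problem, nor its version for finite groups.

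The ingredients have several sources. The bimodules are the Heisenberg modules of Connes and Rieffel \cite{Rie}. Elements of $SO(n,n;\Z)$ give Morita equivalences of noncommutative tori \cite{RSch}, and our actions are modelled on the rational, non-invertible T-dualities of toroidal conformal field theories \cite{BBR}. The algebraic input to Theorem~\ref{thm:vanishing} is a special case of the known analysis of module categories over Tambara--Yamagami categories \cite{Tam,MM}. Unbounded twisted traces were used by Walters \cite{Wal} to detect $K$-theory of orbifolds of rotation algebras. The quantum group in (d) is obtained by a construction of Nikshych \cite{Nik}.

\section{Preliminaries}

All $C^*$-algebras other than multiplier algebras are separable, and $\otimes$ denotes the minimal tensor product. Scalar and right inner products are linear in the second variable.

\subsection{Actions of fusion categories and their $KK$-theory}
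We follow \cite{AKK}. Let $\cC$ be a unitary fusion category, and let $\Bim(P)$ be the $C^*$-tensor category of nondegenerate $P$-$P$ correspondences. A \emph{$\cC$-algebra} is a $C^*$-algebra $P$ with a unitary tensor functor $\cC\to\Bim(P)$, $X\mapsto P_X$. Morphisms are the cocycle homomorphisms. They induce linear maps $P_X\to P'_X$ compatible with all the structure. For any $C^*$-algebra $S$, the correspondences $P_X\otimes S$ make $P\otimes S$ a $\cC$-algebra.

For an ideal $I\subset P$ let $X(I)$ be the closed span of $\langle P_X,IP_X\rangle$, so that $IP_X=P_X\,X(I)$. We call $I$ \emph{invariant} if $X(I)=I$ for all $X\neq0$. In that case $I$ and $P/I$ are $\cC$-algebras.

We use the following results of \cite{AKK}.
\begin{enumerate}[(K1)]
\item The $\cC$-algebras form a triangulated category $KK^{\cC}$, whose exact triangles are those isomorphic to mapping cone triangles. Every homotopy invariant, stable and split exact functor from $\cC$-algebras to abelian groups factors through $KK^{\cC}$.
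\item If $\cD$ is the category of bimodules over a connected $Q$-system in $\cC$, then $KK^{\cC}\simeq KK^{\cD}$. For a finite quantum group $\GG$, the Baaj--Skandalis category $KK^{\GG}$ is equivalent to $KK^{\Rep\GG}$.
\end{enumerate}
Up to Morita equivalence, the equivalences in (K2) and their inverses are given by crossed products with a $Q$-system or with a finite quantum group. Other conventions replace $\GG$ by its dual or its opposite, which does not affect Theorem~\ref{thm:main}.

\begin{definition}\label{def:bootstrap}
The \emph{bootstrap class} $\cB^{\cC}$ is the smallest thick subcategory of $KK^{\cC}$ which is closed under countable direct sums and contains $P\otimes S$ for every type I $\cC$-algebra $P$ and every $C^*$-algebra $S$. The class $\cB^{\GG}\subset KK^{\GG}$ is defined in the same way.
\end{definition}

The usual bootstrap class is obtained by taking only $S=\CC$, and the class considered in \cite{AS} by taking only finite-dimensional $P$. Both are contained in ours.

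\begin{lemma}\label{lem:transport}
The equivalences in {\rm (K2)} preserve nuclearity and identify the bootstrap classes. Restriction to a fusion subcategory maps the bootstrap class into the bootstrap class.
\end{lemma}

\begin{proof}
All these functors commute with suspensions, mapping cones, direct sums and $-\otimes S$. Restriction does not change the underlying algebra. A crossed product $P'$ as in (K2) contains $P$ with finite index. It is thus a subalgebra of the basic construction, which is Morita equivalent to $P$, and it is the range of the dual conditional expectation. So $P'$ is of type I if $P$ is, and nuclear if $P$ is.
\end{proof}

\subsection{Tambara--Yamagami categories}
Let $\Gamma$ be a finite abelian group. Consider a unitary fusion category with simple objects $a\in\Gamma$ and $m$, and with fusion rules
\[
a\otimes b\cong a+b,\qquad a\otimes m\cong m\cong m\otimes a,\qquad m\otimes m\cong\bigoplus_{a\in\Gamma}a .
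\]
By \cite{TY} it is one of the categories $\TY(\Gamma,\chi,\tau)$, where $\chi$ is a nondegenerate symmetric bicharacter and $\tau=\pm|\Gamma|^{-1/2}$. These invariants have the following meaning. After identifying $a\otimes b$ with $a+b$, one can choose unitaries $\lambda_a\colon a\otimes m\to m$ and $\rho_a\colon m\otimes a\to m$ with
\begin{equation}\label{eq:TY}
\begin{gathered}
\lambda_a(1\otimes\lambda_b)=\lambda_{a+b},\qquad \rho_b(\rho_a\otimes1)=\rho_{a+b},\\
\lambda_a(1\otimes\rho_b)=\chi(a,b)\,\rho_b(\lambda_a\otimes1).
\end{gathered}
\end{equation}
If $r\colon\mathbf{1}\to m\otimes m$ is an isometry, then $(1\otimes r^*)(r\otimes1)=\tau\,1_m$.

\begin{definition}
We call $\TY(\Gamma,\chi,\tau)$ \emph{anisotropic} if $\Gamma$ is nontrivial of odd order and $\chi(a,a)\neq1$ for all $a\neq0$.
\end{definition}

\section{An obstruction to the bootstrap property}

\subsection{The Longo--Rehren product}
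Let $P$ and $B$ be $\cC$-algebras. Write $\overline{B}$ and $\overline{B_X}$ for the complex conjugate algebra and correspondences; the order of all products is kept. The crossed product of $P\otimes\overline{B}$ by the Longo--Rehren $Q$-system \cite{LR,CHJP} is a $C^*$-algebra
\[
P\LR B=\bigoplus_{X\in\Irr\cC}P_X\otimes\overline{B_X}.
\]
It contains $P\otimes\overline{B}$ as a nondegenerate subalgebra, and on each summand its norm is equivalent to the Hilbert module norm. After rescaling the summands by positive constants, the product of the $X$- and $Y$-summands is
\begin{equation}\label{eq:LR}
(\xi\otimes\overline{\eta})(\xi'\otimes\overline{\eta'})=\sum_{Z\in\Irr\cC}\ \sum_{v}\ v^*(\xi\otimes\xi')\otimes\overline{v^*(\eta\otimes\eta')},
\end{equation}
where $v$ runs through an orthonormal basis of isometries $Z\to X\otimes Y$. The algebra $B\LR P$ is the complex conjugate of $P\LR B$.

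From now on $\cC=\TY(\Gamma,\chi,\tau)$. Then $P\LR B$ is $\Z/2$-graded with odd part $P_m\otimes\overline{B_m}$. We denote the grading automorphism by $\varepsilon$.

\begin{definition}
Let $T_B(P)=\{x\in K_*(P\LR B)\otimes\Q \mid \varepsilon_*x=-x\}$.
\end{definition}

\begin{lemma}\label{lem:homological}
For fixed $B$, the functors $P\mapsto K_*(P\LR B)$ and $T_B$ are homological functors on $KK^{\cC}$ which commute with countable direct sums. If $B$ is nuclear, they commute with inductive limits.
\end{lemma}

\begin{proof}
By \eqref{eq:LR}, the maps $P_X\to P'_X$ of a cocycle homomorphism induce a $*$-homomorphism $P\LR B\to P'\LR B$ commuting with $\varepsilon$. Looking at one summand at a time, we see that $-\LR B$ preserves homotopies, split extensions, mapping cones and direct sums, and also inductive limits if $B$ is nuclear. It takes the inclusion of a full corner to the inclusion of a full corner. Passing to an eigenspace of an involution is exact on rational vector spaces. The claim now follows from (K1).
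\end{proof}

\subsection{Actions on type I algebras}
If $H$ is a nondegenerate representation of a $\cC$-algebra $P$, then so is $XH:=P_X\otimes_PH$. In this way the representations of $P$ form a module category over $\cC$. In particular $\Gamma$ acts on the spectrum $\widehat{P}$ by homeomorphisms.

Let $H$ be irreducible and let $L\subset\Gamma$ be the stabilizer of its class. Frobenius reciprocity gives
\begin{equation}\label{eq:end}
\dim\End(mH)=\dim\Hom\Bigl(H,\bigoplus_{a\in\Gamma}aH\Bigr)=|L|.
\end{equation}
So $mH$ is a nonzero finite sum of irreducible representations. Its constituents form a single $\Gamma$-orbit. Indeed, they are permuted by $\Gamma$, and if $H_1,H_2\subset mH$, then $H\subset mH_1$ and hence $H_2\subset\bigoplus_a aH_1$.

\begin{lemma}\label{lem:nofixed}
If $\cC$ is anisotropic and $H$ is irreducible, then no constituent of $mH$ lies in the $\Gamma$-orbit of $H$.
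\end{lemma}

\begin{proof}
It suffices to show that $V=\Hom(H,mH)$ vanishes. For $a\in L$ choose a unitary $w_a\colon aH\to H$. Then $w_a(1\otimes w_b)=\psi(a,b)w_{a+b}$ for a $2$-cocycle $\psi$ on $L$. Define invertible operators on $V$ by
\[
\ell_a(T)=(\lambda_a\otimes1)(1_a\otimes T)w_a^{-1},\qquad r_a(T)=(1_m\otimes w_a)(\rho_a^{-1}\otimes1)T .
\]
The relations \eqref{eq:TY} give
\[
\ell_a\ell_b=\psi(a,b)^{-1}\ell_{a+b},\qquad r_ar_b=\psi(a,b)\,r_{a+b},\qquad \ell_ar_b=\chi(a,b)^{-1}r_b\ell_a .
\]
Put $\beta(a,b)=\psi(a,b)\psi(b,a)^{-1}$. Then $(a,a')\mapsto\ell_ar_{a'}$ is a projective representation of $L\times L$ on $V$ with commutator
\[
\Omega\bigl((a,a'),(b,b')\bigr)=\beta(a,b)^{-1}\,\beta(a',b')\,\chi(a,b')^{-1}\,\chi(b,a').
\]
Since $\chi$ is symmetric, exchanging the two factors of $L\times L$ turns $\Omega$ into $\Omega^{-1}$. The radical of $\Omega$ is therefore invariant under the exchange. As $|L|$ is odd, the radical is generated by its elements of the form $(a,\pm a)$. For such an element we have $1=\Omega((a,\pm a),(a,0))=\chi(a,a)^{\pm1}$, and so $a=0$. Hence $\Omega$ is nondegenerate, and $\dim V$ is a multiple of $|L|$.

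On the other hand $(\dim V)^2\le|L|$ by \eqref{eq:end}. If $V\neq0$, it follows that $L=0$ and $mH\cong H$. But then $H\cong mmH\cong\bigoplus_a aH$, which is impossible since $\Gamma\neq0$.
\end{proof}

Call a $\cC$-algebra $P$ \emph{split} if $P=I\oplus m(I)$ for a $\Gamma$-invariant ideal $I$. Then $m(I)$ is $\Gamma$-invariant and $m(m(I))=I$. The central multiplier $z=1_I-1_{m(I)}$ therefore satisfies
\begin{equation}\label{eq:z}
z\xi=\xi z\quad(\xi\in P_a,\ a\in\Gamma),\qquad z\xi=-\xi z\quad(\xi\in P_m).
\end{equation}

\begin{lemma}\label{lem:series}
If $\cC$ is anisotropic, then every type I $\cC$-algebra $P$ has a composition series $(J_\alpha)$ of invariant ideals such that all quotients $J_{\alpha+1}/J_\alpha$ are split.
\end{lemma}

\begin{proof}
By transfinite induction it is enough to find, for $P\neq0$, a nonzero $\Gamma$-invariant ideal $I$ with $I\cap m(I)=0$. If an ideal $I$ has spectrum $U\subset\widehat{P}$, then $m(I)$ has spectrum
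\[
m(U)=\{H\in\widehat{P}\mid\text{some constituent of $mH$ lies in $U$}\}.
\]
This set is open and $\Gamma$-invariant, and it is nonempty if $U$ is.

Since $P$ is of type I, $\widehat{P}$ has a dense open Hausdorff subset $U$ \cite[4.4.5]{Dix}. Intersecting its translates, we may assume that $U$ is $\Gamma$-invariant. By density there is a point $H\in U\cap m(U)$. The orbit of $H$ and the orbit formed by the constituents of $mH$ are finite subsets of $U$, and they are disjoint by Lemma~\ref{lem:nofixed}. Choose disjoint $\Gamma$-invariant open neighbourhoods $U_0$ of the first and $U_1$ of the second. The set $U'=U_0\cap m(U_1)$ is open and $\Gamma$-invariant, and contains $H$. Moreover $m(U')\subset m(m(U_1))=U_1$. So the ideal with spectrum $U'$ has the required property.
\end{proof}

\begin{theorem}\label{thm:vanishing}
Let $\cC$ be anisotropic. Then $T_B(P)=0$ for all $P\in\cB^{\cC}$ and all $\cC$-algebras $B$. If $B$ is nuclear, the same holds when $P$ is an inductive limit of type I $\cC$-algebras.
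\end{theorem}

\begin{proof}
We have $(P\otimes S)\LR B=P\LR(B\otimes\overline{S})$. By Lemma~\ref{lem:homological} we may therefore assume that $P$ is of type I. The series of Lemma~\ref{lem:series} gives a composition series $(J_\alpha\LR B)$ of $P\LR B$ by graded ideals. The algebra $J_{\alpha+1}/J_\alpha$ acts nondegenerately by multipliers on $(J_{\alpha+1}\LR B)/(J_\alpha\LR B)$. So its central symmetry $z$ is a multiplier of this subquotient, and $z$ implements $\varepsilon$ by \eqref{eq:z}. Thus $\varepsilon$ acts trivially on the $K$-theory of each subquotient. The six-term sequence and the continuity of $K$-theory now give $T_B(J_\alpha)=0$ for all $\alpha$.
\end{proof}

\section{Noncommutative tori outside the bootstrap class}

\subsection{The action associated to an even lattice}
Let $W=\R^n\times\R^n$. For $w=(x,y)$ and $w'=(x',y')$ put $Jw=(x,-y)$ and
\[
\omega(w,w')=y\cdot x'-y'\cdot x,\qquad b(w,w')=\omega(w,Jw')=y\cdot x'+y'\cdot x .
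\]
The involution $J$ changes the sign of $\omega$. On $L^2(\R^n)$ consider the Weyl operators $(\pi(w)\xi)(t)=e^{2\pi i\,y\cdot(t-x/2)}\xi(t-x)$ and complex conjugation $\kappa$. They satisfy
\begin{equation}\label{eq:Weyl}
\pi(w)\pi(w')=e^{\pi i\omega(w,w')}\pi(w+w'),\qquad \kappa\,\pi(w)\,\kappa=\pi(Jw).
\end{equation}
For a lattice $\Lambda\subset W$ of full rank let $\Lambda^*=\{g\in W\mid b(g,\Lambda)\subset\Z\}$.

\begin{definition}
The lattice $\Lambda$ is \emph{admissible} if $x\cdot y\in\Z$ for all $(x,y)\in\Lambda$ and $\Lambda^*\cap J\Lambda^*=0$.
\end{definition}

The first condition says that $\Lambda$ is even for the form $b$. It implies $\Lambda\subset\Lambda^*$. We put $\Gamma=\Lambda^*/\Lambda$ and $\chi(g,h)=e^{-2\pi i\,b(g,h)}$.

Let $\hA$ be the noncommutative torus generated by unitaries $u_g$, $g\in\Lambda^*$, with $u_gu_h=e^{\pi i\omega(g,h)}u_{g+h}$. For a coset $a\in\Gamma$ let $A_a$ be the closed span of the $u_g$ with $g\in a$. The algebra on which we will act is $A=A_0$. Let $\Phi\colon\hA\to A$ be the canonical conditional expectation. With the inner product $\Phi(x^*y)$ we have $\hA=\bigoplus_aA_a$ as $A$-$A$ correspondences.

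\begin{example}\label{ex:quadratic}
Let $d$ be as in Theorem~\ref{thm:main}. Embed the ring of integers of $\Q(\sqrt d)$ in $\R^2$ by $k\mapsto(k,k')$, where $k'$ is the Galois conjugate, and call the image $\Lambda_d$. It is even because $kk'\in\Z$. Its dual is the image of the fractional ideal generated by $1/\sqrt d$. Since $(k,-k')=(l,l')$ forces $k=0$ for $k,l\in\Q(\sqrt d)$, the lattice is admissible. The element $1/\sqrt d$ generates $\Gamma\cong\Z/d$, and $\chi(a,a')=e^{4\pi i aa'/d}$. As $d$ is odd and squarefree, $\chi(a,a)\neq1$ for $a\neq0$. The basis $1,(1+\sqrt d)/2$ has symplectic area $\sqrt d$, so $A=A_{\sqrt d}$.
\end{example}

Let $\hA$ act on the Schwartz space $\cS(\R^n)$ from the left and from the right by
\[
u_g\,\xi=\pi(g)\xi,\qquad \xi\,u_g=\pi(-Jg)\xi .
\]
From \eqref{eq:Weyl} we obtain
\begin{equation}\label{eq:leftright}
u_g(\xi u_h)=\chi(g,h)\,(u_g\xi)u_h,\qquad \kappa(u_g\xi)=(\kappa\xi)u_g^* .
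\end{equation}
The lattice $\Lambda^*$ consists exactly of those $g$ for which $\pi(g)$ commutes with $\pi(J\Lambda)$. Let $c$ be the inverse of the covolume of $\Lambda$. By Rieffel's theorem \cite[Sections 2 and 3]{Rie}, the inner products
\[
\lip{\xi}{\eta}=c\sum_{g\in\Lambda^*}\langle u_g\eta,\xi\rangle\,u_g,\qquad
\langle\xi,\eta\rangle_A=\sum_{k\in\Lambda}\langle\xi u_k,\eta\rangle\,u_k
\]
complete $\cS(\R^n)$ to an $\hA$-$A$ imprimitivity bimodule $E$, and there are finitely many $\xi_i\in\cS(\R^n)$ with $\sum_i\lip{\xi_i}{\xi_i}=1$. We regard $E$ as an $A$-$A$ correspondence.

\begin{lemma}\label{lem:action}
Let $\Lambda$ be admissible. The correspondences $A_a$, $a\in\Gamma$, and $E$ are the simple objects of a full tensor subcategory of $\Bim(A)$ equivalent to $\TY(\Gamma,\chi,+|\Gamma|^{-1/2})$. The formula
\[
\mu(\xi\otimes\eta)=c^{-1/2}\,\lip{\xi}{\kappa\eta}
\]
defines a unitary $\mu\colon E\otimes_AE\to\hA$.
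\end{lemma}

\begin{proof}
The unitary $u_g$ commutes with $A$ if and only if $Jg\in\Lambda^*$, that is, if and only if $g=0$. Comparing Fourier coefficients gives $A'\cap\hA=\CC$. Hence $E$ is simple, and the invertible correspondences $A_a$ are simple and pairwise inequivalent. Multiplication in $\hA$ gives unitaries $A_a\otimes_AA_b\to A_{a+b}$. The two actions give unitaries $\lambda_a\colon A_a\otimes_AE\to E$ and $\rho_a\colon E\otimes_AA_a\to E$; for the latter note that $\langle\xi u_g,\eta u_g\rangle_A=u_g^*\langle\xi,\eta\rangle_Au_g$. They satisfy \eqref{eq:TY} by \eqref{eq:leftright}.

The second identity in \eqref{eq:leftright} shows that $\mu$ is balanced and $A$-bilinear, and that
\begin{equation}\label{eq:kappa}
\Phi\bigl(\lip{\kappa\xi}{\kappa\eta}\bigr)=c\,\langle\xi,\eta\rangle_A .
\end{equation}
With $x=\langle\xi,\xi'\rangle_A$ we get
\[
\Phi\bigl(\mu(\xi\otimes\eta)^*\mu(\xi'\otimes\eta')\bigr)=c^{-1}\Phi\bigl(\lip{(\kappa\eta)x}{\kappa\eta'}\bigr)=\langle x^*\eta,\eta'\rangle_A .
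\]
So $\mu$ is isometric. It is surjective because the left inner product is full.

Finally put $r=\sum_i\xi_i\otimes\kappa\xi_i$. Then $\mu(r)=c^{-1/2}1$, so $r$ defines a bimodule map $A\to E\otimes_AE$ with $r^*r=c^{-1}$. By \eqref{eq:kappa} its adjoint is $r^*(\xi\otimes\eta)=\langle\kappa\xi,\eta\rangle_A$. Therefore
\[
(1\otimes r^*)(r\otimes\eta)=\sum_i\xi_i\langle\xi_i,\eta\rangle_A=\eta .
\]
This identity and its adjoint are the conjugate equations. Thus $E$ is self-dual, the category is a unitary fusion category, and $\tau=c>0$.
\end{proof}

\subsection{A twisted cyclic cocycle}
Let $M=A\LR A=M_0\oplus M_1$. We first describe a dense subalgebra of $M$ explicitly.

By \eqref{eq:LR}, the even part $M_0$ is the noncommutative torus spanned by the elements $u_g\otimes\overline{u_h}$ of $\hA\otimes\overline{\hA}$ with $g-h\in\Lambda$. Up to phases these are the products $z_gv_k$, where
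\[
z_g=u_g\otimes\overline{u_g}\quad(g\in\Lambda^*),\qquad v_k=u_k\otimes1\quad(k\in\Lambda).
\]
We identify $z_g$ with the character $e^{2\pi i\omega(g,\,\cdot\,)}$ of the torus $W/J\Lambda$. Every character is of this form, so $C(W/J\Lambda)\subset M_0$. Let $M_0^\infty\subset M_0$ be the algebra of series with rapidly decreasing coefficients.

In the odd part $M_1=E\otimes\overline{E}$ we identify $\xi\otimes\overline{\eta}$, for $\xi,\eta\in\cS(\R^n)$, with the rank one operator $T=\xi\langle\eta,\cdot\,\rangle$ on $L^2(\R^n)$. This extends to a continuous embedding, with dense range, of the space of operators with Schwartz kernel into $M_1$. Formula \eqref{eq:LR}, applied to the unitaries of Lemma~\ref{lem:action}, reads
\begin{gather*}
(u_g\otimes\overline{u_h})\cdot T=\pi(g)T\pi(h)^*,\qquad T\cdot(u_g\otimes\overline{u_h})=\pi(-Jg)T\pi(-Jh)^*,\\
T\cdot T'=c\sum_{g\in\Lambda^*,\,k\in\Lambda}\bigl\langle (z_gv_k)\cdot(\kappa T'\kappa),\,T\bigr\rangle_{\rm HS}\ z_gv_k .
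\end{gather*}
Now write $T=\int_Wf(w)\pi(w)\,dw$ with $f\in\cS(W)$. This transform turns the Hilbert--Schmidt inner product into the inner product of $L^2(W)$, and $\kappa T\kappa$ into $f^\sharp(w)=\overline{f(Jw)}$. For $\varphi\in C^\infty(W/J\Lambda)$, $k\in\Lambda$ and $f,f'\in\cS(W)$ the products in $M$ become
\begin{align}
(\varphi\cdot f)(w)&=\varphi(w)f(w), & (f\cdot\varphi)(w)&=\varphi(Jw)f(w),\label{eq:phi}\\
(v_k\cdot f)(w)&=e^{\pi i\omega(k,w)}f(w-k), & (f\cdot v_k)(w)&=e^{\pi i\omega(k,Jw)}f(w+Jk),\label{eq:v}
\end{align}
and
\begin{equation}\label{eq:odd}
f\cdot f'=\sum_{k\in\Lambda}\Per(F_k)\,v_k,\qquad F_k(w)=e^{-\pi i\omega(k,w)}f(w)\,f'\bigl(J(w-k)\bigr).
\end{equation}
Here $\Per(F)(w)=\sum_{l\in J\Lambda}F(w+l)$. To obtain \eqref{eq:odd}, observe that $F_k=f\,\overline{v_k\cdot f'^\sharp}$, and use the Poisson formula $\Per(F)=c\sum_g\bigl(\int_W\overline{z_g}F\bigr)z_g$. In particular $M^\infty=M_0^\infty\oplus\cS(W)$ is a dense Fr\'echet subalgebra of $M$.

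\begin{lemma}\label{lem:smooth}
The algebra $M^\infty$ and all its matrix algebras are closed under the holomorphic functional calculus of $M$.
\end{lemma}

\begin{proof}
Choose $f_1,\dots,f_r\in C_c^\infty(W)$ with $\sum_i\Per(|f_i|^2)=1$, such that each support is disjoint from its nontrivial $\Lambda$-translates. Then $\sum_if_i\cdot f_i^\sharp=1$ by \eqref{eq:odd}. Put $f_0=f_0^\sharp=1\in M_0$, and let $x_{\rm ev}$ denote the even part of $x\in M$. Then $x=\sum_{i=0}^rf_i\,(f_i^\sharp x)_{\rm ev}$ for all $x\in M$. It follows that $\iota(x)=\bigl((f_i^\sharp xf_j)_{\rm ev}\bigr)_{i,j}$ is a continuous unital homomorphism from $M$ to the corner of $M_{r+1}(M_0)$ defined by the smooth idempotent $\iota(1)$. It also follows that $x\in M^\infty$ if and only if all entries of $\iota(x)$ lie in $M_0^\infty$. The claim thus reduces to the same property of the smooth noncommutative torus $M_0^\infty$, where it is standard.
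\end{proof}

Write $k=(x(k),y(k))$ for $k\in\Lambda$. For $1\le j\le n$ define a linear map $\delta_j$ on $M^\infty$, and a functional $t$, by
\begin{align*}
\delta_j(\varphi v_k)&=\Bigl(\frac{\partial\varphi}{\partial x_j}+\pi i\,y_j(k)\varphi\Bigr)v_k, & \delta_j(f)&=\frac{\partial f}{\partial x_j},\\
t(\varphi v_k)&=0, & t(f)&=\int_{\R^n}f(x,0)\,dx .
\end{align*}

\begin{lemma}\label{lem:trace}
The $\delta_j$ are commuting continuous derivations of $M^\infty$, and $t$ is a continuous trace with $t\circ\delta_j=0$.
\end{lemma}

\begin{proof}
On $M_0^\infty$ the $\delta_j$ generate one-parameter subgroups of the dual torus. The derivative $\partial/\partial x_j$ commutes with $J$, and it takes both $\omega(k,w)$ and $\omega(k,Jw)$ to $y_j(k)$. The Leibniz rule for the remaining products therefore follows by differentiating \eqref{eq:phi}, \eqref{eq:v} and \eqref{eq:odd}. It is clear that the $\delta_j$ commute and that $t\circ\delta_j=0$.

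As $t$ vanishes on even elements, the trace property has to be checked only for one even and one odd element. By \eqref{eq:phi} we have $t(\varphi\cdot f)=t(f\cdot\varphi)$. By \eqref{eq:v},
\begin{align*}
t(v_k\cdot f)&=\int e^{\pi i\,y(k)\cdot x}f\bigl(x-x(k),-y(k)\bigr)\,dx,\\
t(f\cdot v_k)&=\int e^{\pi i\,y(k)\cdot x}f\bigl(x+x(k),-y(k)\bigr)\,dx=e^{-2\pi i\,x(k)\cdot y(k)}\,t(v_k\cdot f).
\end{align*}
The last factor is $1$ because $\Lambda$ is even.
\end{proof}

\begin{theorem}\label{thm:nonvanishing}
For every admissible lattice we have $T_A(A)\neq0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:trace},
\[
\theta(a_0,\dots,a_n)=\sum_{\sigma\in\Sigma_n}\sgn(\sigma)\;t\bigl(a_0\,\delta_{\sigma(1)}(a_1)\cdots\delta_{\sigma(n)}(a_n)\bigr)
\]
is a continuous cyclic $n$-cocycle on $M^\infty$. By Lemma~\ref{lem:smooth} it defines a homomorphism $\langle\theta,\cdot\,\rangle\colon K_n(M)\to\CC$; see \cite[Chapter III]{Con}. Since $\varepsilon^*\theta=-\theta$, we have $\langle\theta,x-\varepsilon_*x\rangle=2\langle\theta,x\rangle$. It therefore suffices to show that this homomorphism is not zero.

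Let $O_1=(-\delta,\delta)^n$ and $O=O_1\times O_1\subset W$, with $\delta>0$ so small that $O$ is disjoint from its nontrivial translates by $\Lambda$, and hence by $J\Lambda$. Write the elements of $C_c^\infty(O)\rtimes_J\Z/2$ as $g+f\varsigma$, where $\varsigma$ is the generator of $\Z/2$. For functions supported in $O$ only the term $k=0$ survives in \eqref{eq:odd}. Together with \eqref{eq:phi} this shows that
\[
j\colon C_c^\infty(O)\rtimes_J\Z/2\longrightarrow M^\infty,\qquad j(g+f\varsigma)=\Per(g)+f
\]
is a homomorphism. There are also two homomorphisms to $C_c^\infty(O_1)$, given by $q_\pm(g+f\varsigma)=(g\pm f)(\,\cdot\,,0)$. The maps $j$ and $q_\pm$ intertwine the derivatives in the $x$-directions, and $t\circ j=\frac12\int(q_+-q_-)$. Consequently
\[
j^*\theta=\tfrac12\,(q_+^*\nu-q_-^*\nu),\qquad\text{where}\quad \nu(h_0,\dots,h_n)=\int_{O_1}h_0\,dh_1\cdots dh_n .
\]
The cocycle $\nu$ pairs nontrivially with the Bott class $\beta\in K_n(C_0(O_1))$.

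On the interval $(-\delta,\delta)$ with the reflection, multiplication by the coordinate is an equivariant map from the trivial line bundle to the sign line bundle which is invertible away from $0$. It defines a compactly supported equivariant $K$-theory class, whose restriction to $0$ is $1-\sgn\in R(\Z/2)$. The external product of $\beta$ with $n$ copies of this class is an element $x\in K_n(C_0(O)\rtimes_J\Z/2)$. Since $(1-\sgn)^n=2^{n-1}(1-\sgn)$, it satisfies $(q_\pm)_*x=\pm2^{n-1}\beta$. The algebra $C_c^\infty(O)\rtimes_J\Z/2$ is dense in $C_0(O)\rtimes_J\Z/2$ and closed under holomorphic functional calculus. So $x$ is represented by an idempotent or an invertible matrix over its unitization. Applying $j$ to this representative gives a class in $K_n(M)$ whose pairing with $\theta$ is $2^{n-1}\langle\nu,\beta\rangle\neq0$.
\end{proof}

Combining Theorems~\ref{thm:vanishing} and~\ref{thm:nonvanishing} we obtain the next statement. With Example~\ref{ex:quadratic} it proves Theorem~\ref{thm:main}(a).

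\begin{corollary}\label{cor:exotic}
Let $\Lambda$ be an admissible lattice whose category $\cC$ is anisotropic. Then $A\notin\cB^{\cC}$, and $A$ is not $KK^{\cC}$-equivalent to an inductive limit of type I $\cC$-algebras.
\end{corollary}

\subsection{Applications}
We first transfer the example to $\Cuntz{2}$, using an action of $\Z/2$ due to Izumi \cite[Section 4]{Izu}. Choose projections $p\le e$ in $\Cuntz{\infty}$ with $[p]=1$ and $[e]=0$ in $K_0(\Cuntz{\infty})=\Z$. The unitary $2p-e$ of $e\Cuntz{\infty}e$ defines a product type action of $\Z/2$ on $(e\Cuntz{\infty}e)^{\otimes\infty}\cong\Cuntz{2}$. Its crossed product $D=\Cuntz{2}\oplus\Cuntz{2}w$ is an inductive limit of algebras satisfying the UCT. It has $K_1(D)=0$ and $K_0(D)=\Z[\frac12]$, the limit of $\Z^2$ under the matrix $\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$. The dual automorphism $\gamma$, which sends $w$ to $-w$, acts on $K_0(D)$ by $-1$.

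Let $\Lambda$, $\cC$ and $A$ be as in Corollary~\ref{cor:exotic}. Define a $\cC$-algebra $N$ by
\[
N=A\otimes\Cuntz{2},\qquad N_a=A_a\otimes\Cuntz{2},\qquad N_m=E\otimes\Cuntz{2}w .
\]
The noncommutative torus $A$ has trivial center and is therefore simple. Kirchberg's absorption theorem \cite{KP} gives $N\cong\Cuntz{2}$. The following is Theorem~\ref{thm:main}(b).

\begin{theorem}\label{thm:O2}
We have $K_*(N\LR P)=0$ for every type I $\cC$-algebra $P$, and $N\LR P$ is $\Cuntz{2}$-stable if $P$ is finite-dimensional. On the other hand $K_*(N\LR A)\otimes\Q\neq0$, so $N$ is not zero in $KK^{\cC}$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:series} gives a composition series of $N\LR P$. As in the proof of Theorem~\ref{thm:vanishing}, each subquotient $R$ has a multiplier $z$ implementing the grading. The projection $(1+z)/2$ is full, because the ideal generated by $I$ contains $m(I)$. The corner which it defines is a direct summand of the even part of $R$. This even part is the tensor product of $\Cuntz{2}$ with the even part of the corresponding subquotient of $A\LR P$. So $R$ is Morita equivalent to an $\Cuntz{2}$-stable algebra, and is thus $\Cuntz{2}$-stable \cite{TW}. Hence $K_*(N\LR P)=0$. If $P$ is finite-dimensional, then $N\LR P$ is the direct sum of these subquotients.

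By construction $N\LR A=(M_0\otimes\Cuntz{2})\oplus(M_1\otimes\Cuntz{2}w)$. This is the fixed point algebra of the involution $\alpha=\varepsilon\otimes\gamma$ of $M\otimes D$. The algebra $M\otimes D$ is free over it with basis $1,\,1\otimes w$, and the resulting composition
\[
M\otimes D\longrightarrow M_2(N\LR A)\longrightarrow M_2(M\otimes D)
\]
is unitarily equivalent to ${\rm id}\oplus\alpha$. So $1+\alpha_*$ factors through $K_*(N\LR A)$. The K\"unneth theorem identifies $1+\alpha_*$ with the map $1-\varepsilon_*$ on $K_*(M)\otimes\Z[\frac12]$. This map is rationally nonzero by Theorem~\ref{thm:nonvanishing}. The last assertion follows from Lemma~\ref{lem:homological}.
\end{proof}

\begin{remark}
If $d$ is prime, then $\cC_d$ is torsion-free in the sense of \cite{ADC}: its only indecomposable module category is the regular one. Indeed, the proof of Lemma~\ref{lem:nofixed} applies to any simple object $H$ of a module category. If $H$ has trivial stabilizer, it therefore generates the regular module. Otherwise $\End(mH)\cong\CC[\Z/d]$, and the $d$ constituents of $mH$ have trivial stabilizers. For certain $3$-cocycle twists of torsion-free groups with the Haagerup property, every action on a $KK$-contractible algebra is equivariantly contractible. This is proved in \cite{AKK} and proposed there as the prototype of a Baum--Connes conjecture for tensor categories. By Theorem~\ref{thm:O2} the statement fails for the finite torsion-free category $\cC_5$.
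\end{remark}

Next let $X$ be a finite CW-complex. By \cite{DP}, the locally trivial bundles $\cA$ with fiber $\Cuntz{\infty}\otimes\K$ form the group $gl_1(KU)^1(X)$ under the tensor product. We identify a bundle with its algebra of sections. Then $\cA\otimes N$ is a locally trivial bundle of $\cC$-algebras with fiber $\Cuntz{2}\otimes\K$. Since $\cA\otimes\Cuntz{2}$ is trivial \cite{DP2}, Theorem~\ref{thm:O2} shows that the underlying bundle is trivial, and so is $(\cA\otimes N)\LR P$ for every finite-dimensional $P$. The following is Theorem~\ref{thm:main}(c).

\begin{theorem}\label{thm:bundles}
If there is a $C(X)$-linear isomorphism of $\cC$-algebras $\cA\otimes N\cong\cA'\otimes N$, then $[\cA]-[\cA']\in gl_1(KU)^1(X)$ has finite order. In particular, over each sphere $S^{2k+1}$ with $k\ge1$ there are infinitely many pairwise non-isomorphic bundles of $\cC$-algebras with fiber $\Cuntz{\infty}\otimes\K\otimes N$.
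\end{theorem}

\begin{proof}
We may assume that $X$ is connected and, after tensoring with the inverse of $\cA'$, that $\cA'$ is trivial. Put $L=N\LR A$. Applying $-\LR A$ shows that $\cA\otimes L$ is a trivial bundle. So evaluation at a point is surjective on $K_*(\cA\otimes L)$. By induction over the cells, $\cA$ satisfies the UCT. Rationally, the evaluation map is therefore the tensor product of $K_*(\cA)\to K_*(\Cuntz{\infty})=\Z$ with the nonzero vector space $K_*(L)\otimes\Q$. Hence some class in $K_0(\cA)$ restricts to a nonzero integer in the fibers.

The stable algebra $\cA\cong\cA\otimes\Cuntz{\infty}$ contains the trivial bundle $\cA\otimes\Cuntz{2}$, and thus a full properly infinite projection. So our class is represented by a projection $p\in\cA$. Let $\mathcal{Q}$ be the universal UHF-algebra and $F=\Cuntz{\infty}\otimes\K\otimes\mathcal{Q}$. In each fiber of $\cA\otimes\mathcal{Q}$ the projection $p\otimes1$ has an invertible class in $K_0(F)=\Q$. The orbit map from $\Aut(F)$ to the space of projections with invertible class is a homotopy equivalence \cite{DP2}. It follows that the principal $\Aut(F)$-bundle of $\cA\otimes\mathcal{Q}$ has a section. By \cite{DP} this means that $[\cA]$ lies in the kernel of $gl_1(KU)^1(X)\to gl_1(KU_{\Q})^1(X)$. The underlying map of spectra is injective on rational homotopy groups, so the kernel is a torsion group. For the last statement note that $gl_1(KU)^1(S^{2k+1})\cong\Z$.
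\end{proof}

We finish with Theorem~\ref{thm:main}(d). An anisotropic category has no fiber functor, by the proof of Lemma~\ref{lem:nofixed}. Following \cite{Nik}, we embed one in a category which is Morita equivalent to a category with a fiber functor.

\begin{theorem}\label{thm:quantumgroup}
There are a finite quantum group $\GG$ with $\dim C(\GG)=1764$ and a nuclear $\GG$-$C^*$-algebra which is not in $\cB^{\GG}$.
\end{theorem}

\begin{proof}
Take $n=2$ and the admissible lattice $\Lambda=\Lambda_{21}\oplus\Lambda_{21}$. Then $\Gamma=(\Z/21)^2$ and $\chi(a,a)=e^{4\pi i(a_1^2+a_2^2)/21}$. Since $-1$ is not a square modulo $3$ or modulo $7$, the associated category $\cC\subset\Bim(A)$ is anisotropic.

Let $s$ exchange the two coordinates of $\R^2$. It acts on $W$ preserving $\omega$ and $\Lambda$, and it commutes with $J$. Let $S\in\Bim(A)$ be the invertible correspondence of the involution $u_k\mapsto u_{sk}$. Then $E'=E\otimes_AS$ is the correspondence obtained by using $Js$ in place of $J$. The proof of Lemma~\ref{lem:action} applies to it without change, with $\xi\mapsto\kappa(\xi\circ s)$ in place of $\kappa$. So the $A_a$ and $E'$ generate a category $\cC'=\TY(\Gamma,\chi',+\frac1{21})$, where $\chi'(a,a')=\chi(a,sa')$. The two factors of $\Gamma$ are isotropic for $\chi'$, so $\chi'$ is hyperbolic. A Tambara--Yamagami category with hyperbolic bicharacter and positive sign has a fiber functor \cite{Tam}, and this functor can be chosen unitary \cite{GHR}.

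Conjugation by $S$ sends $A_a$ to $A_{sa}$ and fixes the class of $E'$. It defines an action of $\Z/2$ on $\cC'$. Moreover $S$ is not isomorphic to any $A_a$. For if $x\in\hA$ satisfies $u_kx=xu_{sk}$ for all $k\in\Lambda$, then the moduli of its Fourier coefficients are invariant under all translations by $k-sk$, and so $x=0$. The subcategory $\widetilde{\cC}\subset\Bim(A)$ generated by $\cC'$ and $S$ is therefore the crossed product $\cC'\rtimes\Z/2$. It has dimension $4\cdot441=1764$, and it contains $\cC$. By Corollary~\ref{cor:exotic} and Lemma~\ref{lem:transport}, $A\notin\cB^{\widetilde{\cC}}$.

The category of bimodules over the $Q$-system $\mathbf{1}\oplus S$ in $\widetilde{\cC}$ is the equivariantization $\cD=(\cC')^{\Z/2}$ \cite{Nik}. The forgetful functor $\cD\to\cC'$, followed by the fiber functor of $\cC'$, is a unitary fiber functor on $\cD$. By Tannaka--Krein duality $\cD=\Rep\GG$ for a finite quantum group $\GG$ of dimension $1764$. By Lemma~\ref{lem:transport}, the equivalences $KK^{\widetilde{\cC}}\simeq KK^{\cD}\simeq KK^{\GG}$ take $A$ to a nuclear $\GG$-$C^*$-algebra outside $\cB^{\GG}$.
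\end{proof}

\end{document}
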